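\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}[1]{\lVert #1\rVert}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\diam}{diam}

\title{The Shortcut Partition Theorem:\\ A Short Proof, Polynomial Bounds, and Steiner Point Removal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{shortcut partition} splits a graph into clusters of small strong diameter so that a shortest path can be traversed in a few hops between the clusters it meets. Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than proved that every $K_r$-minor-free graph has an $(\eps,2^{O(r\log r)}/\eps)$-shortcut partition. Most of their proof goes into building and verifying an intermediate structure, the buffered cop decomposition.

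We give a self-contained proof of about two pages that does without this structure. It consists of a recursion with two rules and an induction along that recursion. Adding a third rule improves the hop bound to $O(r^5)/\eps$. We also give a short reduction from Steiner point removal to a single shortcut partition. Together these improve the distortion for $K_r$-minor-free graphs from $2^{O(r\log r)}$ to $O(r^{10})$.
\end{abstract}

\section{Introduction}

Many algorithms on graph metrics begin by cutting the graph into pieces of small diameter. What they can do next depends on how short paths cross the pieces. In a padded decomposition~\cite{KPR93,AGGNT19}, a short path is likely to stay in one piece. In a scattering partition~\cite{Fil24a}, a short geodesic meets few pieces. A shortcut partition~\cite{CCLMST23,CCLMST24} lets the path meet many pieces, provided a few of them suffice to connect its ends.

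Graphs here are finite and connected, with positive edge weights. We write $\delta_G$ for distance in $G$ and $\len{P}$ for the length of a path $P$. A \emph{clustering} partitions $V(G)$ into connected sets, called \emph{clusters}. Contracting them gives the \emph{cluster graph} $\check G$. The \emph{strong diameter} of a cluster $C$ is the diameter of $G[C]$.

\begin{definition}[\cite{CCLMST24}]
Put $\Delta=\eps\cdot\diam(G)$. A clustering of $G$ is an \emph{$(\eps,h)$-shortcut partition} if it has two properties.
\begin{itemize}
\item \textnormal{[Diameter.]} Every cluster has strong diameter at most $\Delta$.
\item \textnormal{[Low-hop.]} Given a shortest path $P$ from $u$ to $v$, the clusters of $u$ and $v$ are joined in $\check G$ by a path that has at most $\eps h\lceil\delta_G(u,v)/\Delta\rceil$ edges and uses only clusters meeting $P$.
\end{itemize}
\end{definition}

Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than constructed such partitions first for planar graphs~\cite{CCLMST23} and then for all minor-free graphs.

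\begin{theorem}[{\cite[Theorem 1.2]{CCLMST24}}]\label{thm:main}
For every $\eps\in(0,1)$, every edge-weighted $K_r$-minor-free graph has an $(\eps,2^{O(r\log r)}/\eps)$-shortcut partition.
\end{theorem}

From this theorem they obtained tree covers of constant size, optimal approximate distance oracles, and Steiner point removal with constant distortion. Their proof goes through the \emph{buffered cop decomposition}. Later papers use that decomposition as a black box~\cite{Fil24b,BP24,CF25} or randomize its construction~\cite{CCCLPP25}. We know of no other proof of Theorem~\ref{thm:main}.

Our main contribution is a short, direct proof, with $h=4r(3r^2)^r/\eps$. An extension of the argument removes the exponential dependence on $r$, which to our knowledge is new.

\begin{theorem}\label{thm:poly}
For every $\eps\in(0,1)$, every edge-weighted $K_r$-minor-free graph has an $(\eps,216r^5/\eps)$-shortcut partition.
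\end{theorem}

\paragraph{Remark.} As in~\cite{CCLMST24}, the bounds hold for all paths, shortest or not. Let $\cost(P)$ be the least number of \emph{clusters} on a path of $\check G$ that joins the clusters of the ends of $P$ and uses only clusters meeting $P$. If $P$ is cut into consecutive subpaths, its cost is at most the sum of their costs. Call a clustering \emph{$(\Delta,\tau)$-good} if its clusters have strong diameter at most $\Delta$ and $\cost(P)\le\tau\lceil\len{P}/\Delta\rceil$ for every path $P$ with at least one edge. For $\Delta=\eps\cdot\diam(G)$, such a clustering is an $(\eps,\tau/\eps)$-shortcut partition.

\paragraph{Techniques.} Both rules of our recursion come from earlier work. The first is the cop decomposition step of Andreae~\cite{And86} and Abraham, Gavoille, Gupta, Neiman, and Talwar~\cite{AGGNT19}. It keeps a list of pairwise adjacent connected sets, called supernodes, and appends a shortest-path tree that touches them all. The second is a pared-down form of the growth step of~\cite{CCLMST24}: when a supernode loses contact with the current region, the younger supernodes grow into that region. We also take from~\cite{CCLMST24} the ideas of charging growth to lost supernodes, counting clusters along a tree, and jumping to a path's last visit to a cluster.

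The saving is in what must be proved. The analysis in~\cite{CCLMST24} concerns the \emph{finished} supernodes. It shows that they form a tree decomposition, and that each is either adjacent to a given ancestor or far from it within the ancestor's domain. This requires tracking domains that shrink over time, their boundary vertices, a queue of cut-off supernodes, and the supernodes that are already ``spent''. A further induction then bounds the cost of a path.

We need none of these objects, because we follow the path while it is being clustered. Each unassigned stretch of the path is attached to a supernode at some position in the list, and we observe:
\begin{quote}
A step that touches such a stretch either assigns all of it, or breaks it into stretches attached at strictly later positions.
\end{quote}
The list has fewer than $r$ positions, so the breaking has depth less than $r$.

\subsection{Steiner Point Removal}

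An instance of \emph{Steiner point removal} (SPR) is a graph $G$ with a nonempty set $K$ of terminals. A solution is a minor $M$ of $G$ on vertex set $K$, in which an edge $tt'$ has weight $\delta_G(t,t')$. It has \emph{distortion} $\alpha$ if $\delta_M\le\alpha\,\delta_G$ on $K$. Constant distortion was obtained for trees by Gupta~\cite{Gup01} and for series-parallel graphs by Hershkowitz and Li~\cite{HL22}. For general graphs, the best possible distortion lies between $\Omega(\sqrt{\log|K|})$~\cite{CCCZ26} and $O(\log|K|)$~\cite{Fil18}. For $K_r$-minor-free graphs, the bound in~\cite{CCLMST24} is $2^{O(r\log r)}$.

\begin{theorem}\label{thm:spr}
Every SPR instance on a $K_r$-minor-free graph has a solution with distortion $O(r^{10})$.
\end{theorem}

The reduction in~\cite{CCLMST24}, adapted from Filtser~\cite{Fil24a}, uses one $(\eps,\tau/\eps)$-shortcut partition per distance scale and gives distortion $O(\tau^{13})$. Ours uses one partition in total and gives $O(\tau^2)$. Unlike theirs, it changes the edge weights, which is harmless for minor-free graphs.

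\paragraph{Organization.} Section~\ref{sec:spr} gives the reduction from SPR. Section~\ref{sec:main} is the complete proof of Theorem~\ref{thm:main} and can be read first. Section~\ref{sec:poly} proves Theorems~\ref{thm:poly} and~\ref{thm:spr}. No proof relies on a cited result.

\section{Reduction to a Single Shortcut Partition}\label{sec:spr}

\begin{lemma}\label{lem:spr}
Let $\tau\ge1$, and suppose that every edge-weighted $K_r$-minor-free graph has a $(1,\tau)$-good clustering. Then every SPR instance on a $K_r$-minor-free graph has a solution with distortion $(44\tau)^2$.
\end{lemma}

It is standard to use clusters whose diameter is proportional to their distance from $K$; see~\cite{LN05,Fil24a}. We obtain them all at once from a discrete version of the quasihyperbolic metric~\cite{GP76}.

\subsection{Algorithm}

Let $w$ be the weight function of $G$, and put $\rho(v)=\delta_G(v,K)$. Give each edge $uv$ of $G-K$ the weight
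\[
w'(uv)=\frac{w(uv)}{\min\{\rho(u),\rho(v)\}}.
\]
Take a $(1,\tau)$-good clustering of each component of $(G-K,w')$, and make each terminal a singleton cluster. Pick a \emph{center} $z_C$ in every cluster $C$. Give each edge $CD$ of the resulting cluster graph $\check G$ the length
\[
\ell(CD)=\rho(z_C)+\delta_G(z_C,z_D)+\rho(z_D),
\]
and write $\delta_\ell$ for distance in $(\check G,\ell)$. Take a shortest-path forest of $(\check G,\ell)$ rooted at $K$, and let $f(C)$ be the root of $C$. The minor $M$ is obtained by contracting each tree into its root.

\subsection{Distortion Analysis}

For an edge $uv$ of $G-K$ we have $\rho(v)\le\rho(u)+w(uv)\le\rho(u)e^{w'(uv)}$. So on a path of $w'$-length at most $1$ starting at $x$, we have $\rho\le3\rho(x)$ throughout, and the $w$-length is at most $3\rho(x)$. Hence
\begin{equation}\label{eq:center}
\delta_G(x,z_C)\le3\rho(x)\qquad\text{for every cluster $C$ and every $x\in C$.}
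\end{equation}

\begin{claim}\label{clm:reach}
If $v$ lies in cluster $C$ and $t\in K$, then $\delta_\ell(C,\{t\})\le44\tau\,\delta_G(v,t)$.
\end{claim}

\begin{proof}
Let $P$ be a shortest path from $v$ to $t$. For a vertex $x\ne t$ of $P$, let $y$ be the first later vertex with $L:=\delta_G(x,y)>\rho(x)/2$. It exists because $t$ satisfies this inequality. We show that the clusters of $x$ and $y$ are at $\ell$-distance at most $44\tau L$. Starting from $x=v$ and summing over successive steps then proves the claim.

Consider the subpath from $x$ to the predecessor of $y$. If $x\in K$, it is a single vertex. Otherwise it has length at most $\rho(x)/2$, and $\rho\ge\rho(x)/2$ on it, so it avoids $K$ and has $w'$-length at most $1$. In both cases its cost is at most $\tau$. Thus the clusters of $x$ and $y$ are joined by at most $\tau$ edges of $\check G$, through clusters that meet $P[x,y]$.

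On $P[x,y]$ we have $\rho\le3L$. By~\eqref{eq:center}, the centers of these clusters are within $10L$ of $x$, and so have $\rho\le12L$. Each of the edges therefore has $\ell$-length at most $12L+20L+12L=44L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spr}]
The $\ell$-distance between two clusters is at least the distance in $G$ between their centers. Applying Claim~\ref{clm:reach} to $z_C$ and its nearest terminal gives
$\delta_G(z_C,f(C))\le\delta_\ell(C,\{f(C)\})\le44\tau\rho(z_C)$.
For an edge $CD$ of $\check G$, the terminals $f(C)$ and $f(D)$ are equal or adjacent in $M$. Hence
\[
\delta_M(f(C),f(D))\le44\tau\rho(z_C)+\delta_G(z_C,z_D)+44\tau\rho(z_D)\le44\tau\,\ell(CD).
\]
Now let $t,t'\in K$. Summing along a shortest path of $(\check G,\ell)$ and using Claim~\ref{clm:reach} again, we get $\delta_M(t,t')\le44\tau\,\delta_\ell(\{t\},\{t'\})\le(44\tau)^2\delta_G(t,t')$.
\end{proof}

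\section{Shortcut partitions for minor-free graphs}\label{sec:main}

Call a path \emph{short} if its length is at most $1$.

\begin{lemma}\label{lem:main}
Every $K_r$-minor-free graph $G$ has a clustering of strong diameter at most $4r$ in which every short path has cost less than $(3r^2)^r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Lemma~\ref{lem:main}]
Put $d=4r$ and $c=(3r^2)^r$. Given $\Delta>0$, scale the weights so that $\Delta=d$, and apply the lemma. Let $P$ be a path with at least one edge. Group its vertices according to whether their distance along $P$ from its start lies in $[0,1]$, $(1,2]$, and so on. This cuts $P$ into at most $\lceil\len{P}\rceil\le d\lceil\len{P}/\Delta\rceil$ short subpaths. So the clustering is $(\Delta,cd)$-good, and $cd=2^{O(r\log r)}$.
\end{proof}

\subsection{Construction}

Set $R=r$. (Section~\ref{sec:poly} uses a larger value.) The procedure $\textsc{Cluster}(H;X_1,\dots,X_k)$ receives a connected induced subgraph $H$ whose vertices are not yet assigned to clusters. It also receives a list of sets of assigned vertices, called \emph{supernodes}. The first call has $H=G$ and the empty list. Each call applies one of two rules.

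\begin{description}
\item[Plant.] Suppose every $X_i$ has a neighbor $v_i$ in $H$. Pick any vertex $s$ of $H$. In a shortest-path tree of $H$ rooted at $s$, let $T$ be the smallest subtree containing $s,v_1,\dots,v_k$. Append $V(T)$ to the list as a new supernode. We call $T$ its \emph{skeleton} and write $H_T=H$.

For each integer $m\ge0$, the vertices $v$ of $T$ with $mR\le\delta_H(s,v)<(m+1)R$ form a \emph{band}. The components of the subforest of $T$ induced by a band are called \emph{seeds}. Each seed starts a new cluster.

\item[Drop.] Otherwise pick an $X_i$ with no neighbor in $H$, and let $Y=X_{i+1}\cup\dots\cup X_k$, which may be empty. In $G[Y\cup V(H)]$, grow a shortest-path forest rooted at $Y$ that reaches exactly the vertices at distance at most $1$ from $Y$. Each vertex of $H$ that is reached joins the cluster and the supernode of its root. Delete $X_i$ from the list, so that the position of each later supernode decreases by one.
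\end{description}

The call then recurses on each component of the unassigned part of $H$. \emph{Each child call gets its own copy of the updated list}, while the clusters are shared by all calls. The quantity $2|V(H)|+k$ decreases from parent to child, so the recursion ends, with every vertex assigned.

A supernode with skeleton $T$ appears only in the call that plants $T$ and in its descendants. All these calls have $H\subseteq H_T$. In particular, the clusters seeded on $T$ stay inside $H_T$.

\subsection{Analysis: Diameter property}

\begin{invariant}\label{inv}
Every list that occurs has the following properties.
\begin{enumerate}
\item[(1)] Its supernodes are disjoint, connected, and pairwise adjacent. Since $G$ has no $K_r$ minor, there are at most $r-1$ of them.
\item[(2)] Suppose the supernode in position $j$ has skeleton $T$. Then each of its vertices belongs to a cluster seeded on $T$, and is joined to the seed by a path of length at most $r-j$ inside that cluster.
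\end{enumerate}
\end{invariant}

\begin{proof}
Plant appends a connected set of previously unassigned vertices. This set is adjacent to every listed supernode, and all its vertices lie in seeds. Drop attaches each new vertex to its root by a path of length at most $1$, all of which joins the root's cluster and supernode. The position of that supernode decreases by one, so the bound in (2) increases by one.
\end{proof}

\begin{observation}\label{obs:seeds}
Every seed has strong diameter at most $2R$. For a skeleton $T$, a vertex $q$ of $H_T$, and an integer $m\ge1$, at most $(2m+1)r$ seeds of $T$ are within distance $mR$ of $q$ in $H_T$.
\end{observation}

\begin{proof}
Let $s$ be the root of $T$. A seed is a subtree of $T$, and its vertices are within $R$, along this subtree, of the one closest to $s$. The tree $T$ is a union of at most $r$ shortest paths from $s$, and each meets a band in a subpath. So a band has at most $r$ seeds. A vertex $v$ within $mR$ of $q$ satisfies $|\delta_{H_T}(s,v)-\delta_{H_T}(s,q)|\le mR$, which leaves at most $2m+1$ bands.
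\end{proof}

When a vertex is assigned, it enters a supernode of the updated list. By Invariant~\ref{inv}, it is then within $r-1=R-1$ of its seed, inside its cluster. So every cluster has strong diameter at most $4R=4r$.

\subsection{Analysis: Low-hop property}

Put $b=3r^2$. Consider a call $\textsc{Cluster}(H;X_1,\dots,X_k)$ and a path $Q$ in $H$. For $1\le j\le k$, say that $Q$ is \emph{anchored at $j$} if some edge from a vertex $x\in X_j$ to an end of $Q$ extends $Q$ to a short path $xQ$. By convention, every short path in $H$ is anchored at $0$.

\begin{claim}\label{clm:step}
Let $Q$ be anchored at $j$ in some call. Let $A$ be the set of vertices of $Q$ that this call assigns before it recurses.
\begin{enumerate}
\item[(1)] The set $A$ meets fewer than $b$ clusters.
\item[(2)] Unless $A=V(Q)$, the call leaves $X_1,\dots,X_j$ unchanged and in their positions.
\item[(3)] Each component of $Q-A$ is anchored in a child call: at $j$ if $A=\varnothing$, and at a position greater than $j$ otherwise.
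\end{enumerate}
\end{claim}

\begin{proof}
(1) Fix a vertex $q$ of $Q$. Each vertex of $A$ lies in one of the at most $r-1$ supernodes of the updated list. If that supernode has skeleton $T$, then $Q\subseteq H_T$, so the seed of the vertex's cluster is within $1+(R-1)=R$ of $q$ in $H_T$. By Observation~\ref{obs:seeds}, $A$ meets at most $3r(r-1)<b$ clusters.

(2) This is clear for Plant and for $j=0$. So suppose that $j\ge1$ and that the call drops $X_i$. We have $i\ne j$, because $X_j$ has a neighbor on $Q$. If $i<j$, then $X_j\subseteq Y$, so all of $Q$ is within distance $1$ of $Y$ and $A=V(Q)$. If $i>j$, then the rule does not affect $X_1,\dots,X_j$.

(3) A component of $Q-A$ is connected and unassigned, so it lies in the graph of a child call. Its existence means that (2) applies. If $A=\varnothing$, the component is $Q$, and it is still anchored at $j$. Otherwise one of its ends has a neighbor $a\in A$ along $Q$, and adding $a$ to it gives a subpath of $Q$, which is short. By (2), $a$ joined a supernode whose updated position is greater than $j$.
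\end{proof}

\begin{lemma}\label{lem:cost}
If $Q$ is anchored at $j$ in some call, then $\cost(Q)\le b^{r-j}-1$ in the final clustering.
\end{lemma}

\begin{proof}
We use induction from the leaves of the recursion tree upward. Let $A$ be as in Claim~\ref{clm:step}. If $A=\varnothing$, then $Q$ is anchored at $j$ in a child call and we are done. Otherwise, by Claim~\ref{clm:step}(3) and induction, each component of $Q-A$ costs at most $b^{r-j-1}-1$.

Cut $Q$ into consecutive pieces, starting from one end. If the next vertex is in $A$, the next piece runs from it to the last vertex of $A$ in the same cluster. Such a piece costs $1$. If the next vertex is not in $A$, the next piece is the component of $Q-A$ that starts there.

Pieces of the first kind start in distinct clusters, so there are at most $b-1$ of them by Claim~\ref{clm:step}(1). No two pieces of the second kind are consecutive, so there are at most $b$ of those. Therefore
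\[
\cost(Q)\le(b-1)+b\,(b^{r-j-1}-1)=b^{r-j}-1.\qedhere
\]
\end{proof}

Every short path of $G$ is anchored at $0$ in the first call, so it costs less than $b^r$. This proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:main}.

\section{A polynomial hop bound}\label{sec:poly}

Lemma~\ref{lem:cost} gives an exponential bound because it recurses on the stretches between two vertices of $A$. We now make the clusters at the ends of each such stretch adjacent. Only the stretches at the ends of the path then need recursion.

\begin{lemma}\label{lem:poly}
Every $K_r$-minor-free graph has a clustering of strong diameter at most $36r^2$ in which every short path has cost at most $6r^3$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:spr} from Lemma~\ref{lem:poly}]
Repeat the scaling argument of Section~\ref{sec:main} with $d=36r^2$ and $c=6r^3$. It gives a $(\Delta,216r^5)$-good clustering for every $\Delta>0$, which proves Theorem~\ref{thm:poly}. Lemma~\ref{lem:spr} then gives Theorem~\ref{thm:spr}.
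\end{proof}

\subsection{Construction}

Run \textsc{Cluster} with $R=9r^2$, executing the calls one at a time. Order the clusters by time of creation, breaking ties arbitrarily. In a call with graph $H$, a \emph{bridge} is a short path such that
\begin{itemize}
\item its inner vertices are unassigned vertices of $H$, and
\item its ends lie in listed supernodes, in two distinct clusters that are currently not adjacent.
\end{itemize}
A bridge necessarily has an inner vertex. After Plant or Drop, and before recursing, each call applies one more rule.

\begin{description}
\item[Bridge.] While there is a bridge, take the end whose cluster is younger, and add the inner vertices to the cluster and the supernode of that end.
\end{description}

No bridge exists when a call begins. Indeed, the first call has an empty list. Any other call inherits a list for which its parent left no bridge, and adjacent clusters stay adjacent.

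\subsection{Analysis: Diameter property}

Let $\beta(C)$ be the number of bridges that cluster $C$ has received so far. Invariant~\ref{inv}(1) and Observation~\ref{obs:seeds} hold as before, and clusters seeded on $T$ still stay inside $H_T$. Since bridges are short, Invariant~\ref{inv}(2) holds with the bound $r-j+\beta(C)$ for vertices of $C$.

\begin{claim}\label{clm:bridges}
At all times $\beta(C)\le9r(r-1)$ for every cluster $C$. Hence every assigned vertex is within $r-1+9r(r-1)\le R-1$ of its seed, inside its cluster.
\end{claim}

\begin{proof}
Suppose that the claim has held so far and that $C$ is about to receive a bridge. Each bridge of $C$, including this one, leads to an older cluster $D$. These clusters are distinct, because a bridge makes its two clusters adjacent. It suffices to count them.

The bridges of $C$ are added in the call that created $C$ or in its descendants. Since $D$ is older than $C$, its skeleton $T$ belongs to one of the at most $r-1$ supernodes listed just after $C$ was created. The graph $H_T$ contains $C$, $D$, and the bridge. Fix a vertex $q$ in the seed of $C$. The distance in $H_T$ from $q$ to the seed of $D$ is at most
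\[
2R+(R-1)+1+(R-1)<4R.
\]
By Observation~\ref{obs:seeds}, each $T$ accounts for at most $9r$ clusters $D$.
\end{proof}

Every cluster therefore has strong diameter at most $4R=36r^2$.

\subsection{Analysis: Low-hop property}

Claim~\ref{clm:step} remains true when $A$ includes the vertices assigned by Bridge. Part (1) uses the radius bound $R-1$, which Claim~\ref{clm:bridges} provides. For part (2), suppose that $A\ne V(Q)$. As before, Plant or Drop does not affect $X_1,\dots,X_j$. Suppose some bridge is added to one of these sets, and take the first. Its other end is in an older cluster, and the list is in order of planting, so both ends lie in $X_1\cup\dots\cup X_j$. These sets have not changed since the call began. So the path was already a bridge at that time, which is impossible. Part (3) follows from part (2) as before.

\begin{claim}\label{clm:linear}
If $Q$ is anchored at $j\ge1$ in some call, through the vertex $x\in X_j$, then $\cost(xQ)\le(r-j)b$.
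\end{claim}

\begin{proof}
We again use induction from the leaves of the recursion tree upward. If $A=\varnothing$, pass to the child call that contains $Q$. Otherwise let $a$ be the last vertex of $A$ along $xQ$.

The supernode $X_j$ has a neighbor in $H$, so it is not dropped. Thus all of $A\cup\{x\}$ lies in supernodes of the updated list. No bridge remains, so any two vertices of $A\cup\{x\}$ that are consecutive along $xQ$ lie in equal or adjacent clusters. The set $A\cup\{x\}$ meets at most $b$ clusters, so the subpath from $x$ to $a$ costs at most $b$.

If $a$ is the last vertex of $xQ$, we are done, since $j\le r-1$. Otherwise the part of $Q$ after $a$ is anchored in a child call, through $a$, at a position greater than $j$. By induction, the subpath from $a$ to the end costs at most $(r-j-1)b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
It remains to bound the cost of a short path $P$. Follow $P$ down the recursion to the first call that assigns a nonempty set $A$ of its vertices. As in Claim~\ref{clm:linear}, the subpath between the first and last vertices of $A$ costs at most $b$. At most two parts of $P$ lie outside this subpath. Each is anchored in a child call, through a vertex of $A$, at a position at least $1$. By Claim~\ref{clm:linear}, $\cost(P)\le b+2(r-1)b\le6r^3$.
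\end{proof}

\small
\begin{thebibliography}{CCLMST24}

\bibitem[AGGNT19]{AGGNT19} I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar. Cops, robbers, and threatening skeletons: Padded decomposition for minor-free graphs. \emph{SIAM J. Comput.} 48, 2019. arXiv:1311.3048.

\bibitem[And86]{And86} T.~Andreae. On a pursuit game played on graphs for which a minor is excluded. \emph{J. Combin. Theory Ser. B} 41, 1986.

\bibitem[BP24]{BP24} R.~Bourneuf and M.~Pilipczuk. Bounding $\eps$-scatter dimension via metric sparsity. arXiv:2410.10191, 2024.

\bibitem[CCCLPP25]{CCCLPP25} H.-C.~Chang, V.~Cohen-Addad, J.~Conroy, H.~Le, M.~Pilipczuk, and M.~Pilipczuk. Embedding planar graphs into graphs of treewidth $O(\log^3 n)$. \emph{SODA}, 2025. arXiv:2411.00216.

\bibitem[CCCZ26]{CCCZ26} K.~Chandrasekaran, C.~Chekuri, Q.~Chen, and W.~Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.

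\bibitem[CCLMST23]{CCLMST23} H.-C.~Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Covering planar metrics (and beyond): $O(1)$ trees suffice. \emph{FOCS}, 2023.

\bibitem[CCLMST24]{CCLMST24} H.-C.~Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. \emph{SODA}, 2024. arXiv:2308.00555.

\bibitem[CF25]{CF25} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: Optimal padded decompositions for minor-free graphs. arXiv:2504.00278, 2025.

\bibitem[Fil18]{Fil18} A.~Filtser. Steiner point removal with distortion $O(\log k)$. \emph{SODA}, 2018. arXiv:1706.08115.

\bibitem[Fil24a]{Fil24a} A.~Filtser. Scattering and sparse partitions, and their applications. \emph{ACM Trans. Algorithms} 20, 2024. arXiv:2001.04447.

\bibitem[Fil24b]{Fil24b} A.~Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060, 2024.

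\bibitem[GP76]{GP76} F.~W.~Gehring and B.~P.~Palka. Quasiconformally homogeneous domains. \emph{J. Analyse Math.} 30, 1976.

\bibitem[Gup01]{Gup01} A.~Gupta. Steiner points in tree metrics don't (really) help. \emph{SODA}, 2001.

\bibitem[HL22]{HL22} D.~E.~Hershkowitz and J.~Li. $O(1)$ Steiner point removal in series-parallel graphs. \emph{ESA}, 2022. arXiv:2104.00750.

\bibitem[KPR93]{KPR93} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{STOC}, 1993.

\bibitem[LN05]{LN05} J.~R.~Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160, 2005.

\end{thebibliography}

\end{document}
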